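\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\linf}{\lambda_\infty}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Sets of lattice points that do not contain\\ high-dimensional grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rankin's 1961 construction gives subsets of $\{1,\dots,N\}^m$ with density $\exp(-C(\log N)^{1/\lceil m\log k\rceil})$ that contain no homothetic copy of the grid $\{1,\dots,k\}^m$, where $\log=\log_2$. We show that in every sufficiently large dimension, and for every $k\geq2$, this exponent is not the right one for the multidimensional Szemer\'edi theorem. It can be replaced by
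\[\frac1{m\log k+(\frac13-\epsilon)\,m\log m}.\]
For fixed $k$ this is smaller than Rankin's exponent by a factor that tends to infinity with $m$. We also improve the exponent for the lattice points in any large convex body of high dimension. The construction inducts through hyperplane sections of the pattern, chosen to satisfy a Cayley--Bacharach condition.
\end{abstract}

For a finite set $P\subseteq\ZZ^m$, let $r_P(N)$ be the size of the largest subset of $\{1,\dots,N\}^m$ containing no set $x+hP$ with $h\neq0$. Furstenberg \& Katznelson~\cite{FK} proved that $r_P(N)=o(N^m)$. The case $m=1$, $P=[k]:=\{1,\dots,k\}$ is Szemer\'edi's theorem, and there Rankin~\cite{Rankin}, extending Behrend~\cite{Behrend}, showed that
\[\frac{r_{[k]}(N)}N\geq\exp\big(-C(\log N)^{1/\lceil\log k\rceil}\big).\]
Elkin~\cite{Elkin}, Green \& Wolf~\cite{GW} and O'Bryant~\cite{OBryant} improved the lower-order terms. For $k=3$ the constant $C$ has been lowered by Elsholtz, Hunter, Proske \& Sauermann~\cite{EHPS} and by Elsholtz \& Roth~\cite{ER}. Upper bounds of the same quasipolynomial shape were proved by Kelley \& Meka~\cite{KM} for $k=3$, and have been announced for all $k$ in~\cite{OpenAI}. Attention therefore falls on the exponent of $\log N$.

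Every pattern in $\ZZ^m$ lies in a translate of a grid $[k]^m$, so grids are the basic case in higher dimensions. Reading coordinates as base-$k$ digits sends $[k]^m$ to a progression of length $k^m$, and Rankin's bound gives
\begin{equation}\label{equ:rankin}
\frac{r_P(N)}{N^m}\geq\exp\big(-C(\log N)^{1/\lceil\log|P|\rceil}\big)
\end{equation}
for $P=[k]^m$. His argument does not use the equal spacing of the terms, so a generic projection to a line gives~\eqref{equ:rankin} for every $P$. For corners, the constant $C$ obtained by projection was improved by Linial \& Shraibman~\cite{LS}, by Green~\cite{Green}, and by Hambardzumyan, Pitassi, Sherif, Shirley \& Shraibman~\cite{HPSSS}.

For the hypercube $\{0,1\}^m$ the exponent in~\eqref{equ:rankin} is $1/m$. The simplest consequence of our theorem is that this has the wrong order of magnitude.

\begin{corollary}\label{cor}
Let $\epsilon>0$, let $m$ be sufficiently large in terms of $\epsilon$, and let $P=\{0,1\}^m$. There is a constant $C$ such that for all $N\geq2$
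\[\frac{r_P(N)}{N^m}\geq\exp\big(-C(\log N)^{(3+\epsilon)/(m\log m)}\big).\]
\end{corollary}

We actually construct colorings. For $|P|\geq2$, let $\chi_P(N)$ be the least number of colors needed to color $\ZZ^m\cap[-N,N]^m$ with no monochromatic set $x+hP$, $h\ne0$. Define $\dep(P)$ to be the supremum of the positive integers $\tau$ for which
\[\log\chi_P(N)=O\big((\log N)^{1/\tau}\big).\]
Since $r_P(N)\geq N^m/\chi_P(N)$, any positive lower bound on $\dep(P)$ can take the place of $\lceil\log|P|\rceil$ in~\eqref{equ:rankin}. Let $S_m(w)$ be the set of points of $\ZZ^m$ whose coordinates are nonnegative and have sum at most $w$.

\begin{theorem}\label{thm:main}\leavevmode
\begin{enumerate}
\item[(a)] For every $\epsilon>0$ there is an $m_0$ such that for all $m\geq m_0$ and all $k\geq2$,
\[\dep([k]^m)\geq m\log k+\big(\tfrac13-\epsilon\big)m\log m.\]
\item[(b)] For all integers $m,w$ with $2\leq w\leq2^m$,
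\[\dep(S_m(w))\geq m(\log w-\log\log w-3).\]
\item[(c)] Let $m\geq4$ and let $\Omega\subseteq\RR^m$ be a convex body. If $t$ is sufficiently large in terms of $\Omega$, then $P=t\Omega\cap\ZZ^m$ satisfies
\[\dep(P)\geq\log|P|+\tfrac12m\log m-O(m\log\log m),\]
with an absolute implied constant.
\end{enumerate}
\end{theorem}

Corollary~\ref{cor} follows from the case $k=2$ of part (a). For fixed $w$, the pattern in part (b) has only polynomially many points, so~\eqref{equ:rankin} gives a depth of order $\log m$. These are results about high dimensions: we do not improve Rankin's exponent for arithmetic progressions in $\ZZ$.

To describe the method, we first recall Rankin's induction in the form given by O'Bryant~\cite{OBryant}. Write each integer with $d$ digits, spend $2^{O(d)}$ colors to prevent carries, and replace the integer by the sum of the squares of its digits. This shortens the integers by a factor of about $d$, and turns a nonconstant polynomial sequence into one of twice the degree. Each repetition adds one to the depth. The process ends when the degree is too large for the available points to detect, and this is the source of $\log|P|$.

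Our first ingredient runs that process on hyperplanes in place of points. If $a\cdot p=c$, then $a\cdot(x+hp)=a\cdot x+hc$. Thus all the points of $x+hP$ that come from one hyperplane section of $P$ share an integer. Taking inner products with the digits of this shared integer shortens the coordinates, and yet acts linearly on the section. The degree still doubles, but it is now the degree of a polynomial in the \emph{coefficients of the hyperplane}. We can repeat the step $\ell$ times provided that every form of degree less than $2^\ell$ that vanishes on our hyperplanes also vanishes on the hyperplane at infinity. Thinking in terms of shared information goes back to Chandra, Furst \& Lipton~\cite{CFL}, and a single inner product of this kind appears in Beker's construction of skew corner-free sets~\cite{Beker}.

Any $2^\ell$ parallel hyperplanes satisfy the condition, but one of them holds at most a $2^{-\ell}$ share of $P$, so they lead back to $\log|P|$. Our second ingredient is a family of nonparallel sections of a product of two simplices. Each section keeps nearly all of the pattern, and we can gain a constant times $\log m$ in depth for each dimension spent. The third ingredient is a batch code, in the sense of Ishai, Kushilevitz, Ostrovsky \& Sahai~\cite{IKOS}, which finds such a product inside a linear image of the hypercube.

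\section{Notation}

All logarithms and exponentials are to the base 2. A \emph{pattern} is a finite set $P\subseteq\QQ^m$ with at least two points. A \emph{copy} of $P$ is a set $x+hP$ with $x\in\QQ^m$ and $h\in\QQ\setminus\{0\}$. The definitions of $\chi_P$ and $\dep(P)$ apply to all patterns. Giving every point its own color shows that $\dep(P)\geq1$. In estimates involving $N$, the implied constants may depend on the patterns and hyperplanes under discussion.

The standard basis vectors are $e_1,e_2,\dots$, and $e_0=0$. If $z$ is a vector with nonnegative entries, then $|z|$ is their sum. A \emph{form} is a homogeneous polynomial with rational coefficients; zero is a form of every degree.

We record the hyperplane $a\cdot p=c$ as the vector $\lambda=(a,c)\in\ZZ^m\times\ZZ$, and we write
\[P_\lambda:=\{p\in P\colon a\cdot p=c\},\qquad\linf:=(0,1).\]
A finite set $\Lambda\subseteq\ZZ^{m+1}$ is \emph{$D$-binding} if every form of degree less than $D$ that vanishes on $\Lambda$ also vanishes at $\linf$.

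\section{Lemmas}

\begin{lemma}[Depth pulls back]\label{lem:pull}
Let $P\subseteq\QQ^m$ and $P'\subseteq\QQ^{m'}$ be patterns. If $\pi(P)\supseteq P'$ for some affine map $\pi\colon\QQ^m\to\QQ^{m'}$, then $\dep(P)\geq\dep(P')$. The same holds if $P$ contains the image of $P'$ under an injective affine map.
\end{lemma}

\begin{proof}
Write $\pi(p)=Up+y$, and choose a positive integer $\kappa$ so that $\kappa U$ is an integer matrix. The map $u\mapsto\kappa Uu$ sends $[-N,N]^m$ into $[-CN,CN]^{m'}$ for some constant $C$. It sends $x+hP$ onto $\kappa(Ux-hy)+\kappa h\,\pi(P)$, which contains a copy of $P'$. Pulling back a coloring, we get $\chi_P(N)\leq\chi_{P'}(CN)$. For the last sentence, take $\pi$ to be an affine left inverse of the injection.
\end{proof}

The next lemma is the usual device for preventing carries.

\begin{lemma}[Digits inherit linear relations]\label{lem:digits}
Let $R,d,M$ be positive integers, and set $b=R\lceil(2M+1)^{1/d}\rceil$. There is a coloring of $\ZZ\cap[-M,M]$ with at most $R^d$ colors, and for each pair $y,y^*$ of the same color there are integers $\delta_j(y,y^*)$, $0\leq j<d$, with the following properties.
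\begin{enumerate}
\item[(i)] We have $|\delta_j(y,y^*)|<b/R$ and $y-y^*=\sum_jb^j\delta_j(y,y^*)$.
\item[(ii)] Suppose that $y_\nu$ and $y_\nu^*$ have the same color for each $\nu$, and that $\sum_\nu c_\nu(y_\nu-y_\nu^*)=0$ for integers $c_\nu$ with $\sum_\nu|c_\nu|\leq R$. Then $\sum_\nu c_\nu\delta_j(y_\nu,y_\nu^*)=0$ for every $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $y+M$ in base $b$, using $d$ digits. Cut $\{0,\dots,b-1\}$ into $R$ intervals of $b/R$ integers each, and let the color of $y$ record the interval in which each digit lies. Let $\delta_j(y,y^*)$ be the difference of the $j$-th digits. This gives (i). In (ii), the integers $E_j=\sum_\nu c_\nu\delta_j(y_\nu,y^*_\nu)$ satisfy $|E_j|<b$ and $\sum_jb^jE_j=0$. Reducing modulo $b$ shows that $E_0=0$, then that $E_1=0$, and so on.
\end{proof}

\begin{lemma}[Two binding families]\label{lem:binding}
The following sets are $D$-binding.
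\begin{enumerate}
\item[(i)] Any set of $D$ distinct vectors $(a,c)$ with the same $a$.
\item[(ii)] The set $\{\lambda_0+\sum_{i=0}^s\alpha_i\mu_i\colon\alpha\in S_{s+1}(D-1)\}$, whenever $\lambda_0,\mu_0,\dots,\mu_s$ are in $\ZZ^{m+1}$ and $\mu_0+\dots+\mu_s=\linf$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be a form of degree $j<D$ that vanishes on the set. For any $\lambda$, the coefficient of $t^j$ in $g(\lambda+t\linf)$ is $g(\linf)$. It is therefore enough to find a $\lambda$ for which this polynomial in $t$ is zero.

In case (i) take $\lambda=(a,0)$; the polynomial has $D$ roots. In case (ii), the polynomial $G(\alpha)=g(\lambda_0+\sum_i\alpha_i\mu_i)$ has degree less than $D$, so it is a linear combination of the products $\prod_i\binom{\alpha_i}{\beta_i}$ with $|\beta|<D$. By Newton's formula, each coefficient is an iterated difference of values of $G$ on $S_{s+1}(D-1)$. Hence $G$ is zero, and so is $g(\lambda_0+t\linf)=G(t,\dots,t)$.
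\end{proof}

The next lemma says that a subset-sum system with little redundancy can represent every short nonnegative vector, including those with large entries. It is an integer version of the batch codes that Rawat, Song, Dimakis \& G\'al~\cite{RSDG} build from graphs of girth 8. The graph we use is Wenger's~\cite{Wenger}.

\begin{lemma}[A cube covers a large simplex]\label{lem:batch}
Let $q$ be prime and $1\leq w\leq q$. Some rational linear image of $\{0,1\}^{q^3+wq^2}$ contains $S_{q^3}(w)$.
\end{lemma}

\begin{proof}
Index the coordinates of $\QQ^{q^3}$ by $\FF_q^3$, and write $1_X$ for the indicator vector of $X\subseteq\FF_q^3$. Let $\mathcal L$ be the set of the $wq^2$ lines in $\FF_q^3$ with directions $(1,t,t^2)$, $1\leq t\leq w$. Each point is on $w$ of these lines, and any three or fewer of the directions are linearly independent. We show that each element of $S_{q^3}(w)$ is a subset sum of the vectors $1_L$ ($L\in\mathcal L$) and $-1_{\{y\}}$ ($y\in\FF_q^3$).

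Such an element is $\sum_{i=1}^j1_{\{x_i\}}$, where $j\leq w$ and the $x_i$ may repeat. We choose lines $L_i\in\mathcal L$ through $x_i$, one at a time, so that $L_i\setminus\{x_i\}$ misses all the earlier lines. An earlier line $L$ rules out at most one of the $w$ candidates for $L_i$. Indeed, if $x_i\in L$, then only $L$ itself is ruled out. If $x_i\notin L$, then two candidates meeting $L$ would form a triangle with $L$, and the three directions of its sides would be distinct and linearly dependent. As there are fewer than $w$ earlier lines, a choice is always available.

The lines $L_i$ are distinct and the sets $L_i\setminus\{x_i\}$ are disjoint. Hence
\[\sum_{i=1}^j1_{\{x_i\}}=\sum_{i=1}^j1_{L_i}-\sum_{i=1}^j\ \sum_{y\in L_i\setminus\{x_i\}}1_{\{y\}}\]
uses each vector at most once.
\end{proof}

The last lemma is classical, being essentially due to Dvoretzky \& Rogers~\cite{DR}. It is needed only for part (c) of Theorem~\ref{thm:main}.

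\begin{lemma}[Convex bodies contain large simplices]\label{lem:john}
Every convex body $\Omega\subseteq\RR^m$ contains a simplex $x_0+\conv(0,y_1,\dots,y_m)$ with $|\det(y_1,\dots,y_m)|\geq(m/50)^{m/2}\vol\Omega$.
\end{lemma}

\begin{proof}
The statement is affinely invariant, so we may assume that the ellipsoid of least volume containing $\Omega$ is the unit ball. By John's theorem~\cite{John}, there are unit vectors $y_i\in\Omega$ and weights $c_i>0$ with $\sum c_iy_i=0$ and $\sum c_iy_iy_i^T=I$. Thus $0\in\Omega$ and $\sum c_i=m$. By the Cauchy--Binet formula,
\[1=\sum_{|J|=m}\det(y_i\colon i\in J)^2\prod_{i\in J}c_i\leq\frac{m^m}{m!}\max_J\det(y_i\colon i\in J)^2.\]
So one of these determinants has absolute value at least $e^{-m/2}$. The unit ball has volume at most $(2\pi e/m)^{m/2}$, and $2\pi e^2<50$.
\end{proof}

\section{An inductive step and a pattern that withstands it}

\begin{proposition}[Inductive Step]\label{prop:step}
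Let $\ell\geq0$ and $\tau\geq1$ be integers, let $P\subseteq\QQ^m$ be a pattern, and let $\Lambda$ be $2^\ell$-binding. If $P_\lambda$ is a pattern of depth at least $\tau$ for every $\lambda\in\Lambda$, then $\dep(P)\geq\tau+\ell$.
\end{proposition}

\begin{proposition}[Products of Simplices]\label{prop:product}
For all positive integers $s,n,w$,
\[\dep\big(S_s(1)\times S_n(w-1)\big)\geq n\Big(\log\frac{sw}n-1\Big).\]
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:step}}

We attach integer labels to the points of $[-N,N]^m$, and shorten the labels $\ell$ times. We arrange that, at every stage, the labels on a copy of $P$ include a copy of some section $P_\lambda$. At the end we color the labels so as to avoid all of these sections.

\medskip\noindent\emph{Arrays.}
An \emph{array} assigns an element of $\QQ\times\QQ^m$ to each pair $(\lambda,p)$ with $\lambda\in\Lambda$ and $p\in P_\lambda$. For $0\leq i\leq\ell$, let $V_i$ be the set of arrays
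\begin{equation}\label{equ:array}
(\lambda,p)\longmapsto\big(f(\lambda),\ X_\lambda+g(\lambda)\,p\big),
\end{equation}
where the $X_\lambda\in\QQ^m$ are arbitrary, and $f,g$ are forms of degrees $2^i$ and $2^i-1$ with $f(\linf)=g(\linf)$. This is a rational vector space. Fix a positive integer $R$ so that each $V_i$ is the solution set of a system of homogeneous linear equations, each having integer coefficients whose absolute values sum to at most $R$. Note that $R$ does not depend on $N$.

Every $P_\lambda$ has at least two points, so the array~\eqref{equ:array} determines $g(\lambda)$ for all $\lambda\in\Lambda$. Since $\Lambda$ is $2^\ell$-binding and $g$ has degree less than $2^\ell$, it also determines $g(\linf)$. We therefore have a well-defined linear functional
\[T\colon V_i\to\QQ,\qquad T(v):=g(\linf)=f(\linf).\]
If $T(v)\neq0$, then $g(\lambda)\neq0$ for some $\lambda\in\Lambda$.

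\medskip\noindent\emph{Labelings.}
Let $A\subseteq\ZZ^m$. Suppose we are given functions $K_\lambda\colon A\to\ZZ$ and $H_\lambda\colon A\to\ZZ^m$ for $\lambda\in\Lambda$. Whenever $x+hP\subseteq A$, where we now allow $h=0$, they produce the array
\[v(x,h)\colon(\lambda,p)\longmapsto\big(K_\lambda(x+hp),\ H_\lambda(x+hp)\big).\]
We call the functions a \emph{labeling of $A$ of level $i$ and height $M$} if
\begin{itemize}
\item all coordinates of their values lie in $[-M,M]$;
\item every $v(x,h)$ lies in $V_i$; and
\item $T(v(x,h))\neq0$ whenever $h\neq0$.
\end{itemize}
When $h=0$ the entries of the array do not depend on $p$, so $g$ vanishes on $\Lambda$ and $T(v(x,0))=0$.

The set $\ZZ^m\cap[-N,N]^m$ has a labeling of level $0$ and height $M_0=O(N)$. For $\lambda=(a,c)$, put $K_\lambda(u)=a\cdot u$ and $H_\lambda(u)=u$. Then $v(x,h)$ has the form~\eqref{equ:array} with $f(a,c)=a\cdot x+hc$, with $g$ the constant $h$, and with $X_\lambda=x$. We have $f(\linf)=g(\linf)=h$, as required.

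\medskip\noindent\emph{Shortening the labels.}
Suppose that $i<\ell$ and that $A$ has a labeling of level $i$ and height $M$. Let $d$ be a positive integer, and let $b$ be as in Lemma~\ref{lem:digits}. We claim that $A$ can be partitioned into at most $R^{d(m+1)|\Lambda|}$ parts, each of which has a labeling of level $i+1$ and height $db^2$.

Each $u\in A$ carries $(m+1)|\Lambda|$ integers, namely the $K_\lambda(u)$ and the coordinates of the $H_\lambda(u)$. Partition $A$ according to the list of colors that Lemma~\ref{lem:digits} gives to these integers. Let $A'$ be a part, and fix $u^*\in A'$. For $u\in A'$ and $0\leq j<d$, set
\[K_{\lambda,j}(u):=\delta_j\big(K_\lambda(u),K_\lambda(u^*)\big),\qquad H_{\lambda,j}(u):=\delta_j\big(H_\lambda(u),H_\lambda(u^*)\big),\]
where $\delta_j$ acts on vectors coordinate by coordinate. The new labels are
\[K'_\lambda(u):=\sum_jK_{\lambda,j}(u)^2,\qquad H'_\lambda(u):=\sum_jK_{\lambda,j}(u)\,H_{\lambda,j}(u).\]
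Their coordinates are integers of absolute value at most $db^2$.

Suppose that $x+hP\subseteq A'$, and let $v_j$ be the array
\[(\lambda,p)\longmapsto\big(K_{\lambda,j}(x+hp),\ H_{\lambda,j}(x+hp)\big).\]
By Lemma~\ref{lem:digits}(i),
\[v(x,h)-v(u^*,0)=\sum_jb^jv_j.\]
The left side satisfies the equations defining $V_i$. By Lemma~\ref{lem:digits}(ii), so does each $v_j$. We may therefore apply $T$, obtaining
\begin{equation}\label{equ:T}
T(v(x,h))=\sum_jb^j\,T(v_j).
\end{equation}
Write $v_j$ in the form~\eqref{equ:array}, with data $f_j$, $g_j$ and $X_{\lambda,j}$. For $p\in P_\lambda$ we find that
\begin{align*}
K'_\lambda(x+hp)&=\sum_jf_j(\lambda)^2,\\
H'_\lambda(x+hp)&=\sum_jf_j(\lambda)X_{\lambda,j}+\Big(\sum_jf_j(\lambda)g_j(\lambda)\Big)p.
\end{align*}
The forms $f'=\sum_jf_j^2$ and $g'=\sum_jf_jg_j$ have degrees $2^{i+1}$ and $2^{i+1}-1$, and
\[f'(\linf)=g'(\linf)=\sum_jT(v_j)^2.\]
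So the new array lies in $V_{i+1}$. If $h\neq0$, then~\eqref{equ:T} shows that this sum of squares is positive. This proves the claim.

\medskip\noindent\emph{The coloring.}
Set
\[d:=\big\lceil(\log N)^{1/(\tau+\ell)}\big\rceil,\]
and apply the claim $\ell$ times, starting from level $0$. The successive heights satisfy
\[\log M_{i+1}\leq\frac2d\log M_i+O(\log 2d),\]
so that $\log M_i=O(d^{\tau+\ell-i})$ for $0\leq i\leq\ell$. We have now partitioned $\ZZ^m\cap[-N,N]^m$ into $2^{O(d)}$ parts, each with a labeling of level $\ell$ and height $M_\ell$, where $\log M_\ell=O(d^\tau)$.

For each $\lambda\in\Lambda$, the hypothesis $\dep(P_\lambda)\geq\tau$ supplies a coloring $\psi_\lambda$ of $\ZZ^m\cap[-M_\ell,M_\ell]^m$ with $2^{O(d)}$ colors and no monochromatic copy of $P_\lambda$. Color a point $u$ by the part that contains it, together with the list of the $\psi_\lambda(H_\lambda(u))$ for $\lambda\in\Lambda$, where $H_\lambda$ comes from the labeling of that part. This uses $2^{O(d)}$ colors.

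Suppose that $x+hP$ were monochromatic, with $h\neq0$. Then it would lie in one part, and $T(v(x,h))\neq0$. Writing $v(x,h)$ in the form~\eqref{equ:array}, we would have $g(\lambda)\neq0$ for some $\lambda\in\Lambda$. But then
\[\{H_\lambda(x+hp)\colon p\in P_\lambda\}=X_\lambda+g(\lambda)P_\lambda\]
would be a copy of $P_\lambda$ on which $\psi_\lambda$ is constant, a contradiction. Hence $\log\chi_P(N)=O(d)$, which proves Proposition~\ref{prop:step}.

\subsection{Proof of Proposition~\ref{prop:product}}

We may assume that $sw\geq n$. Let $D=2^\ell$ be the largest power of two that is at most $sw/n$.

The pattern consists of $s+1$ simplices, one above each of the points $e_0,\dots,e_s$ of $S_s(1)$. We let these simplices have different sizes. For $\nu\geq0$ and $w_0,\dots,w_s\in\{0,\dots,w\}$, set
\[Q_\nu(w_0,\dots,w_s):=\{(e_i,z)\colon0\leq i\leq s,\ z\in\ZZ_{\geq0}^\nu,\ |z|<w_i\}\subseteq\QQ^s\times\QQ^\nu.\]
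We prove by induction on $\nu$ that if
\begin{equation}\label{equ:budget}
w_0+\dots+w_s>\nu(D-1)+w,
\end{equation}
then $Q_\nu(w_0,\dots,w_s)$ is a pattern of depth at least $\nu\ell+1$.

If $\nu=0$, then~\eqref{equ:budget} forces at least two of the $w_i$ to be positive. The set has at least two points, and so has depth at least $1$.

Now let $\nu\geq1$, and use coordinates $(x_1,\dots,x_s,z_1,\dots,z_\nu)$. For each $\alpha=(\alpha_0,\dots,\alpha_s)\in S_{s+1}(D-1)$, consider the hyperplane
\begin{equation}\label{equ:plane}
z_\nu+\alpha_0\sum_{i=1}^sx_i-\sum_{i=1}^s\alpha_ix_i=\alpha_0.
\end{equation}
Its coefficient vector is $\lambda_0+\sum_{i=0}^s\alpha_i\mu_i$, where $\lambda_0$ records the equation $z_\nu=0$, $\mu_0$ records $x_1+\dots+x_s=1$, and $\mu_i$ records $-x_i=0$ for $i\geq1$. As $\mu_0+\dots+\mu_s=\linf$, Lemma~\ref{lem:binding}(ii) shows that this family is $D$-binding.

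A point $(e_i,z)$ satisfies~\eqref{equ:plane} exactly when $z_\nu=\alpha_i$. The section is therefore the image of
\[Q_{\nu-1}(w_0',\dots,w_s'),\qquad w_i':=\max\{w_i-\alpha_i,0\},\]
under the injective affine map that appends the coordinate $z_\nu$ prescribed by~\eqref{equ:plane}. Since $|\alpha|\leq D-1$, the $w_i'$ satisfy~\eqref{equ:budget} with $\nu-1$ in place of $\nu$. By the inductive hypothesis and Lemma~\ref{lem:pull}, every section has depth at least $(\nu-1)\ell+1$. Proposition~\ref{prop:step} completes the induction.

Finally, $S_s(1)\times S_n(w-1)=Q_n(w,\dots,w)$, and~\eqref{equ:budget} holds because $sw\geq nD$. The depth is thus at least $n\ell+1$, and $\ell\geq\log(sw/n)-1$. This proves Proposition~\ref{prop:product}.

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Grids}

We begin with the hypercube. Fix $0<\eta<1$. For large $m$, let $q$ be the largest prime with $(1+3\eta)q^3\leq m$, and set
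\[n:=q^3,\qquad w:=\lceil\eta q\rceil,\qquad s:=\lceil\eta q^3\rceil.\]
Then $s+q^3+wq^2\leq m$ once $m$ is large. The cube $\{0,1\}^s$ contains $S_s(1)$. Applying Lemma~\ref{lem:batch} to $q^3+wq^2$ further coordinates, and discarding the rest, we see that a linear image of $\{0,1\}^m$ contains $S_s(1)\times S_n(w-1)$. By Lemma~\ref{lem:pull} and Proposition~\ref{prop:product},
\[\dep(\{0,1\}^m)\geq q^3\big(\log(\eta^2q)-1\big).\]
The prime number theorem gives $q^3\sim m/(1+3\eta)$. Since $\eta$ is arbitrary,
\begin{equation}\label{equ:cube}
\dep(\{0,1\}^m)\geq\big(\tfrac13-o(1)\big)m\log m\qquad\text{as }m\to\infty.
\end{equation}
As $m=o(m\log m)$, this proves part (a) for $k=2$.

Now let $k\geq3$, translate the grid to $\{0,\dots,k-1\}^m$, and set $M:=\lfloor(k-1)/2\rfloor\geq k/4$. The vectors $Me_i-e_{i+1}$, $1\leq i<m$, are linearly independent and orthogonal to $a:=(1,M,\dots,M^{m-1})$. For each $y\in[M]^m$, the set
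\[\Big\{y+\sum_{i=1}^{m-1}z_i(Me_i-e_{i+1})\colon z\in\{0,1\}^{m-1}\Big\}\]
has all its coordinates in $[0,2M]$. It therefore lies in the section of the grid by the hyperplane $a\cdot p=a\cdot y$. The $M^m$ numbers $a\cdot y$ are distinct, so Lemma~\ref{lem:binding}(i), Lemma~\ref{lem:pull} and Proposition~\ref{prop:step} give
\begin{align*}
\dep([k]^m)&\geq\lfloor m\log M\rfloor+\dep(\{0,1\}^{m-1})\\
&\geq m\log k-2m-1+\dep(\{0,1\}^{m-1}).
\end{align*}
Together with~\eqref{equ:cube}, this proves part (a), with $m_0$ independent of $k$.

\subsection{Simplices}

Set $s:=\lceil m/\log w\rceil$. Since $1\leq\log w\leq m$, we have $s\leq m$ and $s\log w\leq2m$. The set $S_m(w)$ contains $S_s(1)\times S_{m-s}(w-1)$. By Proposition~\ref{prop:product} (or trivially, if $s=m$),
\begin{align*}
\dep(S_m(w))&\geq(m-s)(\log w-\log\log w-1)\\
&\geq m(\log w-\log\log w-3).
\end{align*}
This is part (b).

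\subsection{Convex bodies}

Shrink and perturb the simplex of Lemma~\ref{lem:john} slightly. We obtain $x_0\in\RR^m$, $\rho>0$ and $v_1,\dots,v_m\in\ZZ^m$ such that $x_0+\rho\conv(0,v_1,\dots,v_m)$ lies in the interior of $\Omega$, and
\begin{equation}\label{equ:det}
\rho^m|\det(v_1,\dots,v_m)|\geq\tfrac12(m/50)^{m/2}\vol\Omega.
\end{equation}
A unimodular change of coordinates affects neither depth nor volume. Using the Hermite normal form, we may therefore assume that $v_i=(v_{i1},\dots,v_{ii},0,\dots,0)$ with $v_{ii}>0$.

Let $t$ be large, and set
\[M:=\lfloor\rho t/(2m)\rfloor,\qquad u_i:=Mv_i-e_{i+1}\quad(1\leq i<m),\qquad u_m:=Mv_m.\]
The $u_i$ form a basis of $\QQ^m$, since $u_i/M\to v_i$. Define $a\in\ZZ^m$ recursively by $a_1=1$ and $a_{i+1}=M\sum_{j\leq i}a_jv_{ij}$. Then $a\cdot u_i=0$ for $i<m$, and as $t\to\infty$
\[D:=a\cdot u_m\sim M^m\prod_iv_{ii}=M^m|\det(v_1,\dots,v_m)|.\]

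For each integer $c$ with $0\leq c<D$, the point $ce_1$ lies on the hyperplane $a\cdot p=c$, and its coefficient of $u_m$ is $c/D$. Subtracting an integer combination of $u_1,\dots,u_{m-1}$, we obtain a lattice point $y_c$ on the same hyperplane whose coefficients in the basis $(u_i)$ all lie in $[0,1)$. That hyperplane then contains the set
\[Y_c:=\Big\{y_c+\sum_{i=1}^{m-1}z_iu_i\colon z\in S_{m-1}(m)\Big\}\subseteq2m\conv(0,u_1,\dots,u_m).\]
Let $p_0$ be a lattice point nearest to $tx_0$. Every point of $p_0+Y_c$ lies within a distance of $t\big(x_0+\rho\conv(0,v_1,\dots,v_m)\big)$ that is bounded independently of $t$. Hence $p_0+Y_c\subseteq P$ for all $c$ once $t$ is large.

We have found $D$ parallel sections of $P$, each containing an injective affine image of $S_{m-1}(m)$. By Lemma~\ref{lem:binding}(i), Lemma~\ref{lem:pull}, Proposition~\ref{prop:step} and part (b),
\[\dep(P)\geq\lfloor\log D\rfloor+m\log m-O(m\log\log m).\]
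Since $|P|\sim t^m\vol\Omega$, inequality~\eqref{equ:det} gives $\log D\geq\log|P|-\frac12m\log m-O(m)$ for large $t$. This proves part (c).

\section{Further Thoughts}

For the hypercube, $m\log m$ is the correct order for what Proposition~\ref{prop:step} and Lemma~\ref{lem:pull} can produce from the trivial base case. Suppose that $\Lambda$ is $D$-binding and that every section has at least $|P|/L$ points. By the $\epsilon$-net theorem~\cite{HW}, some set $Q\subseteq P$ of size $O(mL\log2L)$ meets every section. The form $\prod_{p\in Q}(c-a\cdot p)$ vanishes on $\Lambda$ but not at $\linf$, so $D\leq|Q|$. If we always pass to the smallest section, then there are at most $m$ steps with $D\geq2$, and the values of $L$ have product at most $2^m$. The depth obtained is thus at most $m\log m+O(m)$. We do not know the best constant between $\frac13$ and $1$, nor whether the depth of the hypercube is finite for every $m$.

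On the line, a section is a single point and Proposition~\ref{prop:step} does not apply. Whether $\dep([k])=\lceil\log k\rceil$ remains open. Theorem~\ref{thm:main} shows that if Rankin's exponent is correct for arithmetic progressions, the reason cannot lie in the number of points alone.

\end{document}
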